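\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[lemma]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\sm}{\wedge}
\newcommand{\ot}{\otimes}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}

\title{Higher exponents for the periodic homotopy groups of spheres}
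\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether the exponent theorem for the homotopy groups of spheres has an analogue in which $p$ is replaced by $v_i$. For every prime, every sphere of dimension at least $2$, and all $2\le i<h$, we show that no power of $v_i$ annihilates the $v_h$-periodic homotopy groups, either telescopically or $K(h)$-locally. In contrast, we prove that a $v_1$-exponent always exists $K(2)$-locally, extending a calculation of Wang. Along the way, we establish a twisted form of the periodicity theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By theorems of James and Toda, the $p$-torsion in the homotopy groups of a sphere $S^q$ is annihilated by a single power of $p$. At odd primes, the optimal power was found by Cohen, Moore, and Neisendorfer \cite{CMN79}. In chromatic homotopy theory, $p=v_0$ is the first of a sequence of periodicity operators $v_0,v_1,v_2,\ldots$, and one would like to know whether the higher ones obey similar bounds. For $v_1$, this question appears on Hovey's problem list \cite{Hov}.

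The $v_h$-periodic homotopy groups of a pointed space $X$ are captured by a $T(h)$-local spectrum $\Phi_hX$, the value of the Bousfield--Kuhn functor \cite{Kuh08}. Let $V$ be a finite spectrum of type $i$ with a $v_i$-self map $v$. We say that a spectrum $Z$ has a $v_i$-exponent if some power of $v$ annihilates $\pi_*(Z\sm V)$. The classical results show that $\Phi_hS^q$ has a $v_0$-exponent. In his thesis \cite{Wan15}, Wang computed the homotopy groups of $L_{K(2)}\Phi_2S^3$ for $p\ge5$ and found that they are annihilated by $v_1^2$. He suggested that this might be an instance of a general boundedness phenomenon for unstable $v_i$-torsion, and the problem is recorded in Heuts's survey \cite[Problem (B)]{Heu20}. We are not aware of any other case that has been decided.

Our main theorem (Theorem \ref{main}) shows that the general statement is false.

\begin{thm*}
Let $p$ be any prime, $q\ge2$, and $2\le i<h$. Then neither $\Phi_hS^q$ nor $L_{K(h)}\Phi_hS^q$ has a $v_i$-exponent.
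\end{thm*}

In other words, as $M$ runs through the generalized Moore spectra of type $h$, the $v_h$-periodic homotopy groups $\pi_*(\Phi_hS^q\sm V\sm M)$ contain $v$-torsion of arbitrarily large order. The same conclusion holds for the special unitary and symplectic groups.

The strategy resembles an argument of Barthel and Frankland on completed power operations. To prove that an element $\nu$ induces a nilpotent map on the algebraic approximation functors modulo the maximal ideal, they invert $\nu$, show that the completed extended powers then vanish, and use the finiteness of these extended powers to turn vanishing into nilpotence \cite[\S4.2]{BF15}. Our proof concerns $Y=\Phi_hS^q$, which is assembled from finitely many summands of completed extended powers. In outline, for $i=h-1$, it goes as follows. If $Y$ has a $v_i$-exponent, then inverting $v$ kills $Y$. We show that it also kills the completed smash product of $Y$ with each of these extended powers, and hence the ring $Y\ot DY$. This forces $v$ to act nilpotently on the Morava $E$-homology of $Y$, which a length computation rules out.

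In \cite{BF15} the element is inverted before completing, whereas here it is inverted afterwards. The difference is measured by Tate constructions. We control them by descent along a group $\cG$ with $\pi_1\cG\ne0$, and this descent is conservative only at heights $i\ge2$. At odd primes we also have to adjoin higher roots of unity without losing the exponent, which requires a twisted periodicity theorem (Proposition \ref{twisted}).

Our second result (Theorem \ref{height2}) shows that the hypothesis $i\ge2$ cannot be dropped. It extends the qualitative part of Wang's theorem to all spheres and all primes, without computing any homotopy groups.

\begin{thm*}
For every prime $p$ and every $q\ge2$, the spectrum $L_{K(2)}\Phi_2S^q$ has a $v_1$-exponent.
\end{thm*}

Therefore, $L_{K(h)}\Phi_hS^q$ has $v_i$-exponents for all $i<h$ if and only if $h\le2$. We do not decide whether $v_1$-exponents exist for $h\ge3$, or telescopically for $h=2$. We also make no claim about the torsion in the groups $\pi_*(S^q;V)$ before $v_h$ is inverted.

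\subsection*{Organization}
Section \ref{prelim} collects facts about higher cyclotomic extensions and proves twisted periodicity. In Section \ref{spheres}, we bound the Morava $E$-homology of $\Phi_hS^q$ from below and state the main theorem, which is proved in Section \ref{proof}. Section \ref{two} treats height $2$.

\subsection*{Notation and conventions}
All spectra are $p$-local, and commutative rings are $\mathbb E_\infty$-rings. We write $\sm$ for the ordinary smash product, $\ot$ for the localized one, and $D$ for duals. Group algebras $R[X]$ over a $T(j)$-local ring are $T(j)$-localized. For an elementary abelian $p$-group $G$, we put $G^*=H^1(BG;\F_p)$. If $E$ is a Morava $E$-theory of height $j$, then $T(j)$-local $E$-modules are $K(j)$-local, and the dualizable ones are perfect \cite[\S10]{Mat16}.

\section{Preliminaries and twisted periodicity}\label{prelim}

In this section we show that exponents survive localization at a greater height and the adjunction of a higher $p$th root of unity.

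\subsection{Exponents and cyclotomic extensions}

\begin{defn}
Let $V$ be a finite spectrum of type $i$ with a $v_i$-self map $v$. A spectrum $Z$ has a \textbf{$v_i$-exponent} if $v^N$ acts as zero on $\pi_*(Z\sm V)$ for some $N$.
\end{defn}

By the thick subcategory theorem and the asymptotic uniqueness of self maps \cite{HS98}, this does not depend on $V$ or $v$. The spectra with a $v_i$-exponent form a thick subcategory, and they are $T(i)$-acyclic.

\begin{thm}\mbox{}\label{recall}
Let $j\ge1$.
\begin{enumerate}
\item \cite{Kuh04,CSY22} The category $\Sp_{T(j)}$ is $\infty$-semiadditive. Hence, in any presentably symmetric monoidal $\Sp_{T(j)}$-linear category, limits over $\pi$-finite spaces agree with colimits, commute with tensor products, and preserve dualizable objects.
\item \cite{CSY24} There is a faithful $\F_p^\times$-Galois extension $A_j$ of $S_{T(j)}$, which is a factor of $S_{T(j)}[B^jC_p]$ and so carries a map $\omega\colon\Sigma^j\F_p\to gl_1A_j$. It splits into weight spaces $A_j=\bigoplus_{w\in\Z/(p-1)}\cL^{\ot w}$, with $\cL$ invertible.
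\item \cite[Theorem A]{BCSY24} For connective $\pi$-finite $\F_p$-modules $N$, the map $\omega$ induces natural equivalences of commutative rings $A_j[N]\simeq A_j^{\Omega^{\infty-j}N^*}$. In particular, $A_j[B^jC_p]\simeq A_j^{\F_p}$ and $A_j[B^{j-1}C_p]\simeq A_j^{BC_p}$.
\item \cite[Theorem B]{BCSY24} Let $X$ be a connected $\pi$-finite space such that $\pi_1X$ is a $p$-group and $\pi_{j+1}X=0$. Then a local system of $T(j)$-local spectra on $X$ vanishes if its limit does.
\end{enumerate}
\end{thm}

\subsection{Twisted periodicity}

\begin{prop}\label{twisted}
If $M$ is a finite spectrum of type $j$, then $A_j\sm M$ is a finite wedge of suspensions of $L_{T(j)}M$.
\end{prop}

The $K(j)$-local analogue is familiar from Gross--Hopkins duality, so the point is the telescopic statement. For $p=2$ there is nothing to prove, and we assume that $p$ is odd until the end of the proof.

Let $X_m$ be the summand of Ravenel's spectrum $X(p^m)$ cut out by the Quillen idempotent \cite[6.5.1]{Rav86}. It is a homotopy commutative ring spectrum with mod $p$ homology $P=\F_p[t_1,\ldots,t_m]$, and the connectivity of the ring map $X_m\to BP$ tends to infinity with $m$. The modules $X_{m*}X_m$ and $X_{m*}\mathbb{C}P^{p^m}$ are free, because the same is true for $X(p^m)$ \cite[\S1]{DHS88}. The maximal ideal $\mathfrak a\subset X_{m*}$ is the kernel of the mod $p$ Hurewicz map. It is therefore invariant, with $X_{m*}X_m/\mathfrak a=P$.

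The next lemma uses a variant of J.~Smith's construction of finite complexes from idempotents \cite[Appendix C]{Rav92}.

\begin{lemma}\label{realize}
Let $r=p^m$, and let $Z$ be a finite torsion spectrum. Suppose that $a\in X_{m*}Z$ survives to the $E_{r^3}$-page of the $X_m$-based Adams spectral sequence. Then there is a finite spectrum $C$ of type $0$ such that $a\ot1\in X_{m*}(Z\sm\End C)$ lies in the Hurewicz image.
\end{lemma}

\begin{proof}
Let $H=\tilde H_*(\mathbb{C}P^r;\F_p)$. The matrix coefficients of the coaction on $H$ generate $P$, so $\Spec P$ is a closed subgroup scheme of $\GL(H)$. For $k\ge1$, let $\mathrm{St}_k$ be the $k$th Steinberg module of $\GL(H)$, of highest weight $(p^k-1)(r-1,\ldots,1,0)$. It is an indecomposable tilting module, and it is injective over the $k$th Frobenius kernel \cite[II.10.2, II.E]{Jan03}. Its highest weight is a $p$-regular partition of $n=(p^k-1)r(r-1)/2$. By Schur--Weyl duality, $\mathrm{St}_k$ is thus the image of an idempotent of $\F_p[\Sigma_n]$ acting on $H^{\ot n}$ \cite[\S4]{Erd94}.

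Since $\Q$ is a splitting field for $\Sigma_n$, this idempotent lifts to $\Z_{(p)}[\Sigma_n]$. Let $C$ be the corresponding stable summand of $(\mathbb{C}P^r)^{\sm n}$. Its mod $p$ homology is $\mathrm{St}_k$, its cells lie in even dimensions between $0$ and $r^3p^k$, and $X_{m*}C$ is free.

Suppose that the cells of $Z$ have dimension at least $c$. The comodule $Q=X_{m*}(Z\sm DC)$ is killed by a power of $p$ and vanishes below degree $c-r^3p^k$. Its $\mathfrak a$-adic filtration is finite in each degree. So the $E_2$-page for $Z\sm DC\sm C$ is built from groups $\Ext_P(\F_p,Q'\ot\mathrm{St}_k)$, where $Q'$ vanishes in the same range.

Let $P'\subset P$ be the Hopf subalgebra of $p^k$th powers. The comodule $Q'\ot\mathrm{St}_k$ is injective over $P/\!/P'$. Hence these groups have the form $\Ext_{P'}(\F_p,Q'')$ with $Q''\subset Q'\ot\mathrm{St}_k$. The augmentation ideal of $P'$ vanishes below degree $2p^k$, and therefore
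\[E_2^{s,t}=0\quad\text{for}\quad t<c-r^3p^k+2p^ks.\]
For $s\ge r^3$, this covers all stems $t-s<c+r^3(p^k-1)$. If $k$ is large, the remaining differentials on $a\ot1$ have zero target. The spectral sequence converges, since all spectra involved are bounded below.
\end{proof}

\begin{proof}[Proof of Proposition \ref{twisted}]
Write $A=A_j$ and $K=K(j)$. It suffices to show that $\cL\sm M$ is a suspension of $L_{T(j)}M$.

\textbf{Step 1: a primitive class.} Let $M_0$ be a generalized Moore spectrum of type $j$ which is an $\mathbb E_2$-ring \cite{Bur22}. In the commutative ring $BP_*(A\sm M_0)$, the ideal $I_j=(p,\ldots,v_{j-1})$ is nilpotent. Moreover $v_j$ is invertible there, because a $v_j$-self map of $M_0$ is a $T(j)$-equivalence. The module $K_*A$ is finite and even, being a summand of $K_*B^jC_p$. Hence $E(j)_*(A\sm M_0)$ is a quotient of the completed $E(j)$-homology of $A$, which is free. It follows that the map $BP_*(A\sm M_0)\to K_*(A\sm M_0)$ lands in $K_*A\ot1$ and induces an isomorphism
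\[K_*\ot_{BP_*}BP_*(A\sm M_0)\cong K_*A.\]

Like any nonzero comodule, $BP_*(\cL\sm M_0)/I_j$ has a nonzero primitive. Its annihilator is an invariant ideal that contains $I_j$ but no power of $v_j$, so it equals $I_j$. By Landweber exactness, the image $\alpha\in K_*\cL$ of this primitive is nonzero. Any lift $a\in BP_*(\cL\sm M_0)$ is primitive modulo a nilpotent ideal containing $p$, so $a^{p^e}$ is primitive for large $e$. Taking $p$th powers preserves weights, and we will repeatedly replace $a$ and $\alpha$ by such powers.

\textbf{Step 2: realization.} Write $\cL\sm M_0$ as a filtered colimit of finite torsion spectra. We see that $a$ comes from a primitive in $X_{m*}(\cL\sm M_0)$ for some $m$. The $X_m$-based Adams spectral sequence of $A\sm M_0$ consists of graded commutative rings killed by a fixed power of $p$. By the Leibniz rule, after replacing $a$ by a $p$-power we may assume that it survives to $E_{r^3}$, where $r=p^m$. This already holds at a finite stage of the colimit. Lemma \ref{realize} now gives a finite ring spectrum $W_0=M_0\sm\End C$ of type $j$ and an element of $\pi_*(\cL\sm W_0)$ with $K$-Hurewicz image $\alpha\ot1$.

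\textbf{Step 3: all finite spectra.} We follow \cite[\S3]{HS98}. Let $W$ be finite of type at least $j$. Call $f\in\pi_*(\cL\sm\End W)$ a \emph{twisted self map} if its $K$-Hurewicz image is $\alpha^{p^e}\ot\mathrm{id}$ for some $e$. Left multiplication by the element of Step 2 is a twisted self map of $W_0$. Retracts clearly inherit twisted self maps.

Let $g\colon W\to W'$ be a map, and let $f$ and $f'$ be twisted self maps of $W$ and $W'$ with the same $e$. They define commuting elements in the homotopy of the ring spectrum $A\sm\End(W)^{\mathrm{op}}\sm\End(W')$. This spectrum is $K(n)$-acyclic for all $n\ne j$, including $n=\infty$, and $f-f'$ has zero $K$-Hurewicz image. By the nilpotence theorem, $f-f'$ is nilpotent. It is also $p$-power torsion, so $f=f'$ after passing to $p$-powers. Then $f'g=gf$, and we obtain an induced map $f''$ on the cofiber of $g$. On $K$-homology it has the form $\alpha^{p^e}\ot\theta$ with $(\theta-1)^2=0$, so its $p$th power is a twisted self map.

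By the thick subcategory theorem, $M$ has a twisted self map. This is a $K$-equivalence $\Sigma^nL_{T(j)}M\to\cL\sm M$ between dualizable $T(j)$-local spectra. The endomorphism ring of its cofiber is $T(j)$-local and $K$-acyclic, hence zero by the nilpotence theorem.
\end{proof}

For a spectrum $Z$, put $\Lambda_jZ=L_{T(j)}(A_j\sm Z)$. The functor $\Lambda_j$ is exact and lax symmetric monoidal.

\begin{cor}\label{propagate}
If $Z$ has a $v_i$-exponent and $j>i$, then so does $\Lambda_jZ$.
\end{cor}

\begin{proof}
There is a tower of generalized Moore spectra $M_n$ of type $j$, each with $2^j$ cells, such that $Z'\simeq\lim_nZ'\sm M_n$ for all $T(j)$-local $Z'$ \cite[\S4, \S7]{HSt99}. If $v^N$ kills $\pi_*(Z\sm V)$, then $v^{2^jN}$ kills $\pi_*(Z\sm V\sm M_n)$. It still does so after inverting a $v_j$-self map of $M_n$. By Proposition \ref{twisted}, it therefore kills $\pi_*(\Lambda_jZ\sm V\sm M_n)$. The Milnor sequence shows that $v^{2^{j+1}N}$ kills $\pi_*(\Lambda_jZ\sm V)$.
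\end{proof}

\section{The Bousfield--Kuhn functor on spheres}\label{spheres}

We first recall the Goodwillie tower of an odd sphere, and then use it to measure the size of the Morava $E$-homology of $\Phi_hS^q$.

Let $G_k=C_p^k$, let $\bar\rho$ be its reduced real regular representation, and let $\epsilon_k\in\Z_{(p)}[\GL_k(\F_p)]$ be the Steinberg idempotent. Put $L(k)_q=\epsilon_k(BG_k)^{q\bar\rho}$. Up to suspension, this is a summand of the extended power $(S^q)^{\sm p^k}_{hG_k}$.

\begin{thm}[Arone--Mahowald, Arone--Dwyer]\label{tower}
\cite{AM99,AD01} For odd $q\ge1$, the spectrum $\Sigma^{-q}\Phi_hS^q$ has a finite filtration with quotients $\Sigma^{-k}L_{T(h)}L(k)_q$ for $0\le k\le h$. The double suspension respects these filtrations, and on the quotients it is induced by the inclusion $q\bar\rho\subset(q+2)\bar\rho$.
\end{thm}

See also \cite[\S5]{BR20} for this formulation.

\begin{defn}
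A space is \textbf{spherical} if it is a sphere of dimension at least $2$, or the total space of a nonempty finite tower of fibrations over a point whose fibers are odd spheres of dimension at least $3$.
\end{defn}

\begin{prop}\label{length}
Let $X$ be spherical, and let $E$ be a Morava $E$-theory of height $h$.
\begin{enumerate}
\item The spectrum $\Phi_hX$ lies in the thick subcategory generated by the spectra $L_{T(h)}BG_+$ with $G$ elementary abelian. In particular, it is dualizable.
\item The localization of $\pi_*(E\ot\Phi_hX)$ at the prime ideal $(p)\subset E_0$ is nonzero.
\end{enumerate}
\end{prop}

\begin{proof}
The functor $\Phi_h$ preserves fiber sequences, and there is a $p$-local fiber sequence
\begin{equation}\label{ehp}
S^{2m-1}\to\Omega S^{2m}\to\Omega S^{4m-1}.
\end{equation}
So (1) follows from Theorem \ref{tower}, because $S^{q\bar\rho}$ is a finite $G_k$-complex.

For (2), let $O$ be the discrete valuation ring $(E_0)_{(p)}$. If $E^*Z$ is finitely generated and $p$-power torsion, let $\chi(Z)$ be the length of $O\ot_{E_0}E^0Z$ minus that of $O\ot_{E_0}E^1Z$. This is additive in cofiber sequences. We claim that
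\begin{equation}\label{chi}
\chi(\Phi_hS^{2m+1})=m\delta,\qquad\text{where}\quad\delta=(-1)^h\prod_{a=1}^{h-1}(p^a-1).
\end{equation}
Granting this, \eqref{ehp} gives $\chi(\Phi_h\Omega S^{2m})=-m\delta$. Thus $\chi(\Phi_hX)\ne0$ for all spherical $X$, and (2) follows by duality.

Let $q$ be odd and $G=G_k$. By \cite[Theorem C]{HKR00}, after a faithfully flat extension of $E_0[1/p]$, the module $\tilde E^*(BG^{q\bar\rho})$ splits into summands indexed by the homomorphisms $\alpha\colon\Z_p^h\to G$. If $\alpha$ has image $H$, its summand is obtained by extension of scalars from $\tilde H^*((S^{q\bar\rho})^H;\Q)^G$.

We check that $\epsilon_k$ kills the summands with $H\ne G$. The stabilizer of $\alpha$ in $\GL_k(\F_p)$ is $\Hom(G/H,H)\rtimes\GL(G/H)$, and it acts on the summand by the sign of its permutation action on $G/H$. The $\Hom(G/H,H)$-invariants of the Steinberg representation form a multiple of the Steinberg representation of $\GL(G/H)$. If $G/H$ has rank at least $2$, the latter is irreducible and not one-dimensional. If $G/H$ has rank $1$ and $p$ is odd, it is trivial while the sign character is not. If $G/H$ has rank $1$ and $p=2$, the summand is already zero, since $G$ reverses the orientation of the fixed sphere.

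The group $\GL_k(\F_p)$ acts freely on the surjections $\alpha$, with one orbit for each $k$-dimensional subspace $W\subset\F_p^h$. Each orbit contributes rank $p^{\binom k2}$ to $E^0L(k)_q$, and nothing in odd degrees.

The Thom isomorphism for $\bar\rho\ot\mathbb C$ commutes with $\GL_k(\F_p)$. It identifies the map $E^*L(k)_{q+2}\to E^*L(k)_q$ with multiplication by the Euler class $c$ of $\bar\rho\ot\mathbb C$. On the summand indexed by $W$, the class $c$ acts by $\prod_{0\ne w\in W}x(w)$, where the $x(w)$ are the coordinates of the $p$-torsion points of the formal group. The product of $x(w)$ over all nonzero $w\in\F_p^h$ is $p$ times a unit of $E_0$. Counting the subspaces through a given $w$, we find that the determinant of $c$ has valuation
\[n_k=p^{\binom k2}\binom{h-1}{k-1}_p,\]
where the second factor is a Gaussian binomial coefficient and $n_0=0$.

For an endomorphism of a finitely generated $O$-module which is rationally invertible, the valuation of the determinant is the length of the cokernel minus that of the kernel. Therefore, by the Gaussian binomial theorem,
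\[\chi\big(\mathrm{cofib}(\Phi_hS^q\to\Sigma^{-2}\Phi_hS^{q+2})\big)=\sum_{k=1}^h(-1)^kn_k=-\prod_{a=1}^{h-1}(1-p^a)=\delta.\]
Since $\Phi_hS^1=0$, this proves \eqref{chi}.
\end{proof}

\begin{rmk}
At height $2$, formula \eqref{chi} agrees with the calculation of Zhu \cite{Zhu18}, which builds on work of Rezk. The proposition implies that $v$ is never nilpotent as a self map of the \emph{spectrum} $\Phi_hS^q\sm V$ when $0<i<h$. This is why exponents for spheres have to be formulated in terms of homotopy groups.
\end{rmk}

We can now state the main theorem in its general form. The cases $R=S_{T(h)}$ and $R=S_{K(h)}$ give the statement in the introduction, because $\Phi_hX$ is dualizable.

\begin{thm}\label{main}
Let $2\le i<h$, let $X$ be a spherical space, and let $R$ be a nonzero $T(h)$-local commutative ring. Then $R\ot\Phi_hX$ does not have a $v_i$-exponent.
\end{thm}

\section{Proof of the main theorem}\label{proof}

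Throughout this section, we fix $i$, $h$, and $R$ as in Theorem \ref{main}, and put $d=h-i$. Let $B=A_h\ot R$, which is nonzero, and let $\cD$ be the category of dualizable $T(h)$-local $B$-modules. Define exact lax symmetric monoidal functors $\ell_j\colon\cD\to\Sp_{T(j)}$ for $i\le j\le h$ by
\[\ell_h(Z)=Z,\qquad\ell_j(Z)=\Lambda_j\ell_{j+1}(Z),\]
and write $\ell=\ell_i$. Note that $\ell_j(B)$ is a commutative $A_j$-algebra.

\subsection{Reduction to the key property}

The functor $\ell$ does not commute with limits over $BC_p$. The following proposition says that, on a suitable direct factor, its kernel is nevertheless closed under them.

\begin{prop}\label{key}
There are an idempotent $u\in\pi_0\ell(B)$ and maps of commutative rings $B\to E\to E'$, where $E$ and $E'$ are Morava $E$-theories of heights $h$ and $i$, such that the following hold for all $Y\in\cD$.
\begin{enumerate}
\item If $u\ell(Y)=0$, then $u\ell(Y^{BC_p})=0$.
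\item If $u\ell(Y\ot_BDY)=0$, then $E'\sm_E(E\ot_BY)=0$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $R\ot\Phi_hX$ has a $v_i$-exponent, and let
\[Y=B\ot\Phi_hX=\Lambda_h(R\ot\Phi_hX).\]
By Corollary \ref{propagate}, $\ell_{i+1}(Y)$ has a $v_i$-exponent. It is thus $T(i)$-acyclic, so $\ell(Y)=0$. Applying Proposition \ref{key}(1) repeatedly, we get $u\ell(Y^{BG})=0$ for all elementary abelian $G$. By Proposition \ref{length}(1), the object $Y\ot_BDY=F(\Phi_hX,Y)$ lies in the thick subcategory of $\cD$ generated by the $Y^{BG}$. Hence Proposition \ref{key}(2) gives $E'\sm_E(E\ot\Phi_hX)=0$.

Thick subcategories of perfect $E$-modules are determined by their supports in $\Spec E_0$ \cite[\S2]{Mat15}. By Proposition \ref{length}(2), the one generated by $E\ot\Phi_hX$ contains $E/p$. It follows that $E'/p=0$, which is a contradiction.
\end{proof}

\subsection{Flags of characters}

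Let $G$ be an elementary abelian $p$-group. We are going to attach a flag in $G^*$ to each point $s$ of $\Spec\pi_0\ell(B^{BG})$. An idempotent of $\pi_0\ell_j(B^{BG})$ determines one of $\pi_0\ell(B^{BG})$, and so takes the value $0$ or $1$ at $s$. Identities between idempotents of $\pi_0\ell(B^{BG})$ can be checked pointwise. For $e\in\pi_0\ell_j(B^{BC_p})$ and $x\in G^*$, we write $e(x)$ for the pullback of $e$ along $x\colon BG\to BC_p$.

For $Z\in\cD$, the functor $W\mapsto\ell_j(F(W_{hG},Z))$ on finite genuine $G$-spectra is exact. It is therefore represented by a genuine $G$-spectrum $\ul\ell_j(Z)$, which is lax symmetric monoidal in $Z$. The $H$-fixed points of $\ul\ell_j(Z)$ are $\ell_j(Z^{BH})$. Its map from fixed points to homotopy fixed points is the comparison map
\[\kappa_j\colon\ell_j(Z^{BG})\to\ell_j(Z)^{BG}.\]

\begin{lemma}\label{split}
For $i\le j\le h$, there is an idempotent $e_j\in\pi_0\ell_j(B^{BC_p})$ with the following property. For every $Z\in\cD$ and every basis $x_1,\ldots,x_r$ of $G^*$, the map $\kappa_j$ is the projection onto the summand cut out by $\prod_ae_j(x_a)$.
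\end{lemma}

\begin{proof}
For $G=C_p$, apply $L_{T(j)}$ to the Tate square of $\ul\ell_j(Z)$. The Tate construction vanishes by Theorem \ref{recall}(1). So $\ell_j(Z^{BC_p})$ is the product of $\ell_j(Z)^{BC_p}$ and the localized geometric fixed points. This splitting is lax monoidal in $Z$. For $Z=B$ it defines $e_j=(1,0)$, and in general it is the splitting induced by $e_j$. For $G=C_p^r$, the map $\kappa_j$ is a composite of $r$ such projections.
\end{proof}

Put $N_j(s)=\{x\in G^*\mid e_j(x)=1\text{ at }s\}$. By naturality, $\kappa_j$ sends every $e_j(x)$ to $1$. For $G=C_p^2$, this says that $e_j(ax+bx')=1$ wherever $e_j(x)=e_j(x')=1$. Since also $e_j(0)=1$, the set $N_j(s)$ is a subspace. The map $\kappa_{j-1}$ factors through $\Lambda_{j-1}\kappa_j$, so it sends $e_j$ to $1$ as well. We obtain a flag
\[N_i(s)\subset N_{i+1}(s)\subset\cdots\subset N_h(s)=G^*.\]

\begin{lemma}\label{blueshift}
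The codimension of $N_i(s)$ in $G^*$ is at most $d$.
\end{lemma}

\begin{proof}
By naturality in $G$, it suffices to show that $\varepsilon=\prod_{x\ne0}(1-e_i(x))$ vanishes when $G$ has rank $d+1$. This idempotent restricts to zero on every proper subgroup. Hence the geometric $G$-fixed points of $\varepsilon\ul\ell_i(B)$ agree with its fixed points $\varepsilon\ell(B^{BG})$.

By the computation of the Balmer spectrum for abelian groups \cite[\S1]{BHN19}, there is a finite $G$-spectrum $W$ whose geometric $H$-fixed points have type $h+1-\operatorname{rank}H$ for all $H\subset G$. The underlying spectrum of $W$ is $T(h)$-acyclic. So $F((W'\sm DW)_{hG},B)=0$ for every finite $G$-spectrum $W'$, which means that $\ul\ell_i(B)\sm W=0$. Taking geometric $G$-fixed points, we see that the $T(i)$-local spectrum $\varepsilon\ell(B^{BG})$ is killed by smashing with a finite spectrum of type $i$. It is therefore zero.
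\end{proof}

Next, we use the roots of unity to put coordinates on the steps of the flag. A similar use of the Fourier transform appears in Ragimov's description \cite{Rag26} of the splitting algebras of transchromatic character theory.

Let $i<j\le h$. A class $x\in G^*$ defines a map $\Sigma^{j-1}\F_p\to(\Sigma^j\F_p)^{BG}$. Composing with $\omega$ gives a map $\Sigma^{j-1}\F_p\to gl_1(A_j^{BG})$, which is additive in $x$. By Theorem \ref{recall}(3), we get a map of commutative rings
\begin{equation}\label{fourier}
A_{j-1}^{\F_p}\simeq A_{j-1}[B^{j-1}C_p]\to\Lambda_{j-1}(A_j^{BG})\to\Lambda_{j-1}(\ell_j(B)^{BG}).
\end{equation}
By Lemma \ref{split}, the target is the factor of $\ell_{j-1}(B^{BG})$ on which all $e_j(x')$ equal $1$. For $G=C_p$ and $x$ the identity, we thus obtain orthogonal idempotents $f_{j,c}\in\pi_0\ell_{j-1}(B^{BC_p})$ for $c\in\F_p$, with sum $e_j$. For $x\in N_j(s)$, let $\lambda_j(x)$ be the unique $c$ such that $f_{j,c}(x)=1$ at $s$.

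\begin{lemma}\label{linear}
The function $\lambda_j\colon N_j(s)\to\F_p$ is linear and vanishes on $N_{j-1}(s)$.
\end{lemma}

\begin{proof}
Additivity can be checked for $G=C_p^2$, on the target of \eqref{fourier}. The map \eqref{fourier} for $x+x'$ is obtained from those for $x$ and $x'$ by means of the diagonal of $B^{j-1}C_p$. By naturality of the Fourier transform, this diagonal corresponds to addition in $\F_p$.

In particular, $f_{j,c}(0)=0$ for $c\ne0$. So $\kappa_{j-1}(f_{j,c})$ is an idempotent of $\ell_{j-1}(B)^{BC_p}$ which vanishes at the base point. Since $BC_p$ is connected, it is zero. This says that $e_{j-1}f_{j,c}=0$.
\end{proof}

\begin{defn}
A tuple $(x_{i+1},\ldots,x_h)$ in $G^*$ is a \textbf{frame} at $s$ if $f_{j,1}(x_j)=1$ at $s$ for all $j$, that is, if $x_j\in N_j(s)$ and $\lambda_j(x_j)=1$.
\end{defn}

Let $P\subset\GL_d(\F_p)$ be the $p$-group of substitutions $x_j\mapsto x_j+\sum_{k<j}a_{jk}x_k$.

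\begin{cor}\label{frames}
A frame $x$ at $s$ is a basis of $G^*/N_i(s)$. Given such a frame, a tuple $x'$ is a frame at $s$ if and only if $x'\equiv gx$ modulo $N_i(s)$ for some $g\in P$, and then $g$ is unique.
\end{cor}

\begin{proof}
By Lemma \ref{linear}, $x_j$ lies in $N_j(s)$ but not in $N_{j-1}(s)$. By Lemma \ref{blueshift}, each of the $d$ quotients $N_j(s)/N_{j-1}(s)$ then has dimension one, and $\lambda_j$ identifies it with $\F_p$. Both claims follow.
\end{proof}

\subsection{Proof of the key property}

We will show that the frames form a torsor, and descend along it. Since $\ell$ does not satisfy a K\"unneth formula, this has to take place in an auxiliary category.

The functor $\ell$ is a commutative algebra for the Day convolution on the category of exact functors $\cD\to\Sp_{T(i)}$. Let $\cC$ be its category of modules. It is presentably symmetric monoidal and $\Sp_{T(i)}$-linear, with unit $\one=\ell$. For $Z\in\cD$, the free module on the functor corepresented by $DZ$ is $y(Z)=\ell(Z\ot_B-)$. This defines a symmetric monoidal functor $y\colon\cD\to\cC$. Evaluation at $B$ is a functor $\Gamma\colon\cC\to\Sp_{T(i)}$ which preserves limits and satisfies $\Gamma y=\ell$.

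Put $H_G=y(B^{BG})$. This is a dualizable commutative algebra in $\cC$, and we have $H_G\ot H_{G'}\simeq H_{G\times G'}$. Since Lemma \ref{split} holds for all $Z$, the comparison map $H_G\to\one^{BG}$ in $\cC$ is the projection onto the factor cut out by $\prod_ae_i(x_a)$.

From now on, let $G=C_p^d$, with coordinates $x=(x_{i+1},\ldots,x_h)$. Put
\[t(x)=\prod_jf_{j,1}(x_j),\qquad\cF=t(x)H_G.\]
The group $\cG=BG\rtimes P$ acts on the space $BG$ by translations and automorphisms, and hence on $H_G$. By Corollary \ref{frames} it fixes $t(x)$, so it acts on the commutative algebra $\cF$.

\begin{lemma}\label{torsor}
There is an idempotent $u\in\pi_0\ell(B)$ such that $\cF^{h\cG}\simeq u\one$ as algebras. Moreover, $\cF\ot H_{C_p}$ is a finite product of copies of $\cF^{BC_p}$.
\end{lemma}

\begin{proof}
The action and the multiplication define a map
\[H_G\ot H_G\to H_G^{\cG}=\prod_{g\in P}H_G^{BG}.\]
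Its component at $g$ is the automorphism induced by the shear $(a,b)\mapsto(a,ga+b)$ of $BG\times BG$, followed by the comparison map on the second factor. So this component is the projection onto the factor cut out by
\[\varepsilon_g=\prod_je_i\big(x'_j-(gx)_j\big),\]
where $x'$ denotes the coordinates of the second copy of $G$. Corollary \ref{frames}, applied to $G\times G$, shows that $t(x)t(x')$ is the sum of the orthogonal idempotents $t(x)\varepsilon_g$. We conclude that $\cF\ot\cF\to\cF^{\cG}$ is an equivalence.

Let $U=\cF^{h\cG}$. By Theorem \ref{recall}(1), $U$ is dualizable, and taking fixed points commutes with tensor products. Taking fixed points on the second factor of $\cF\ot\cF$ shows that the unit map $\cF\to\cF\ot U$ is an equivalence. Taking fixed points once more shows that $U\to U\ot U$ is an equivalence. Thus the fiber $I$ of $\one\to U$ satisfies $I\ot U=0$. Since $DU$ is a $U$-module, we also have $DU\ot I=0$, so the boundary map $U\to\Sigma I$ is null. Hence $U$ is a direct factor of $\one$, which gives $u$.

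For the last claim, let $x'$ be the last coordinate of $G\times C_p$. By Corollary \ref{frames}, $t(x)$ is the sum of the orthogonal idempotents $t(x)e_i(x'-z)$ for $z\in G^*$. After a shear, each of them cuts out a copy of $\cF^{BC_p}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
(1) Suppose that $u\ell(Y)=0$. Then
\[\Gamma(y(Y)\ot\cF)^{h\cG}\simeq\Gamma(y(Y)\ot u\one)=u\ell(Y)=0.\]
The only nontrivial homotopy groups of $B\cG$ are $\pi_1=P$ and $\pi_2=G$. Because $i\ge2$, Theorem \ref{recall}(4) applies, and we get $\Gamma(y(Y)\ot\cF)=0$. By Lemma \ref{torsor}, it follows that $\Gamma(y(Y)\ot\cF\ot H_{C_p})=0$. Taking $\cG$-fixed points gives $u\ell(Y^{BC_p})=0$.

(2) We use two results. First, every nonzero $T(j)$-local commutative ring maps to a Morava $E$-theory of height $j$ \cite[Theorem D]{BSY22}. Second, for a Morava $E$-theory $E_j$ of height $j$, there is a nonzero $K(j-1)$-local commutative $E_j$-algebra $C$ with natural equivalences $C\sm_{E_j}E_j^X\simeq C^{LX}$, where $X$ is a $\pi$-finite $p$-space and $LX$ is its free loop space \cite{Sta13,Lur19}.

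Choose a map $B\to E_h$. Given $E_j$, choose a map $\Lambda_{j-1}C\to E_{j-1}$. This produces maps
\[B\to E_h\to E_{h-1}\to\cdots\to E_i\]
such that $E_j$ is an $A_j$-algebra and $E_{j-1}\sm_{E_j}E_j^X\simeq E_{j-1}^{LX}$. Take $E=E_h$ and $E'=E_i$. For $Z\in\cD$, define perfect modules $Z_h=E_h\ot_BZ$ and $Z_{j-1}=E_{j-1}\sm_{E_j}Z_j$. Since $Z_j$ is a $T(j)$-local $A_j$-module, we inductively obtain lax symmetric monoidal transformations $\ell_j(Z)\to Z_j$.

We claim that $f_{j,1}$ has nonzero image in $\pi_0(B^{BC_p})_{j-1}$. It suffices to check this after mapping further to $E_{j-1}\sm_{E_j}E_j^{BC_p}$. Let $X=B^{j-1}C_p$. By Theorem \ref{recall}(3), this ring is $E_{j-1}\sm_{E_j}E_j[X]$, and the $A_{j-1}[X]$-module structure given by \eqref{fourier} comes from the translation action of $X$ on itself. Dualizing the character isomorphism identifies this module with $E_{j-1}[LX]$. The constant loops form an $X$-equivariant retract of $LX$, so $E_{j-1}[X]\simeq E_{j-1}^{\F_p}$ is a retract of this module. Each of the $p$ basic idempotents of $A_{j-1}^{\F_p}$ acts nontrivially on that retract, which proves the claim.

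The module $\pi_0(B^{BC_p})_{j-1}$ is finite and free over the local ring $\pi_0E_{j-1}$. So $f_{j,1}$ cuts out a free summand of positive rank, and this persists after base change to $E_i$. Tensoring these summands together, we see that $t(x)$ has nonzero image in $\pi_0(B^{BG})_i$. Since $\cF$ is an algebra over $u\one$, we have $t(x)=ut(x)$. Hence $u$ maps to a nonzero idempotent of the local ring $\pi_0E_i$, that is, to $1$.

Finally, the ring map $\ell(Y\ot_BDY)\to\End_{E_i}(Y_i)$ sends $u$ to $1$. If $u\ell(Y\ot_BDY)=0$, it follows that $Y_i=0$.
\end{proof}

\section{The height 2 case}\label{two}

For $i=1$, the descent used above is no longer conservative, since $BC_p$ has nontrivial characters $K(1)$-locally. In this section we show that at height $2$ only the nontrivial characters occur, and deduce the following.

\begin{thm}\label{height2}
If $X$ is spherical, then $L_{K(2)}\Phi_2X$ has a $v_1$-exponent.
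\end{thm}

The argument is an estimate in the style of Tate and Sen. For related applications of $p$-adic methods to the Morava stabilizer group, see \cite{BMR26}. By \eqref{ehp} and thickness, it suffices to treat $Y=L_{K(2)}\Phi_2S^{2m+1}$.

\subsection{Composition factors}

Let $E$ be the height $2$ Morava $E$-theory of the Honda formal group over $k=\F_{p^2}$, and write $E_*(-)$ for completed homology. Let $\mathbf G$ be the universal deformation, viewed as a $p$-divisible group over $E_0$. The residue field of $O=(E_0)_{(p)}$ is $K=k(\!(u_1)\!)$, and $\mathbf G$ is ordinary over $K$. Let $U_b$ be the open normal subgroup of the Morava stabilizer group consisting of the automorphisms congruent to $1$ modulo $p^b$. We always take $b\ge2$ to be sufficiently large.

Let $S$ be the finite free $E_0$-algebra which classifies subgroups of order $p$ in $\mathbf G$. The ring $S/p$ is reduced, and $K\ot_{E_0}S=K\times K'$, where $K'$ classifies splittings of the connected-\'etale sequence of $\mathbf G[p]$ \cite[Chapter 13]{KM85}.

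Let $F/K$ be the extension obtained by identifying the connected part of $\mathbf G[p]$ with $\mu_p$ and the \'etale part with $\Z/p$. Its degree is prime to $p$, and $U_b$ acts on $F$ compatibly with both identifications. In particular, $F\ot_{E_0}E_{2t}\cong F$ equivariantly. The algebra $F\ot_KK'$ is a reduced $\mu_p$-torsor. It therefore has the form $F[z]/(z^p-f)$, where $f\in F$ is not a $p$th power. The lines $Fz^a$, for $a\in\Z/p$, are stable under $U_b$.

\begin{lemma}\label{factors}
For every $t$, the $U_b$-equivariant vector space $F\ot_{E_0}E_t(Y/p)$ is a successive extension of lines $Fz^a$ with $a\ne0$.
\end{lemma}

\begin{proof}
Let $N$ be an $O$-module of finite length with a semilinear action of $U_b$. Extend the scalars of its composition factors to $F$, and let $[N]$ be their sum in the Grothendieck group of equivariant $F$-vector spaces. We repeat the proof of \eqref{chi} with $[N]$ in place of the length.

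The cofiber of $L(1)_q\to L(1)_{q+2}$ is a mod $p$ Moore spectrum, so it contributes $[F]$. The module $E^*L(2)_q$ is free and even \cite[\S5]{BR20}, and we saw that $c$ acts on $N=E^0L(2)_q$ as $p$ times a unit. So the second layer contributes $[N/p]$, with the opposite sign. By the character calculation, $N[1/p]$ is the Steinberg summand of the ring of full level $p$ structures over $E_0[1/p]$. Since $\Q[\mathbb P^1(\F_p)]$ is the sum of the trivial and the Steinberg representation, this summand is $(S/E_0)[1/p]$. The class of the reduction of a stable lattice does not depend on the lattice, and so
\[[N/p]=[S/p]-[F]=\sum_{a\in\Z/p}[Fz^a].\]
The refined Euler characteristic of $E^*Y$ is therefore $\pm m\sum_{a\ne0}[Fz^a]$.

By \cite{Zhu18}, $E_*Y$ is concentrated in a single parity. The same then holds for $O\ot_{E_0}E^*Y$, so no composition factors cancel. Passing from cohomology to homology replaces $a$ by $-a$, and $E_t(Y/p)$ is a submodule or a quotient of a homology group of $Y$.
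\end{proof}

We equip finite-dimensional $K$-vector spaces with $u_1$-adic norms. An additive operator $\theta$ is called bounded if $\|\theta\|=\sup_{x\ne0}|\theta x|/|x|$ is finite.

\begin{lemma}\label{invertible}
There are elements $\gamma\in U_b$, arbitrarily close to $1$, such that $\gamma-1$ has a bounded inverse on $K\ot_{E_0}E_t(Y/p)$ for all $t$.
\end{lemma}

\begin{proof}
This space is an equivariant summand of its base change to $F$. By Lemma \ref{factors}, it therefore suffices to treat the lines $Fz^a$ with $a\ne0$.

Let $\pi$ be a uniformizer of $F$, and put $\eta(\gamma)=|\gamma\pi/\pi-1|$. This is the norm of $\gamma-1$ on $F$, and it tends to $0$ as $\gamma\to1$. It does not vanish identically on any $U_b$. Indeed, elements that act trivially on $F$ lift to automorphisms of $\mathbf G$ over $k[[u_1]]$. These commute because $\mathbf G$ is generically ordinary, whereas $U_b$ is not abelian.

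Since $df/d\pi\ne0$, there is a constant $\beta>0$ such that $|\gamma f/f-1|=\beta\eta(\gamma)$ whenever $\eta(\gamma)$ is small. For small nonzero $\eta(\gamma)$, the element $\zeta=\gamma z/z\in F$ then satisfies
\[|\zeta^a-1|=|\zeta-1|=(\beta\eta(\gamma))^{1/p}>\eta(\gamma).\]
For $x\in F$, we have $(\gamma-1)(xz^a)=\big((\zeta^a-1)\gamma x+(\gamma-1)x\big)z^a$. The first term is a bijection which multiplies norms by $|\zeta-1|$, and the second has strictly smaller norm. So the sum has a bounded inverse.
\end{proof}

\subsection{From invertibility to exponents}

\begin{proof}[Proof of Theorem \ref{height2}]
Let $v$ be a $v_1$-self map of $S/p$, which acts on $E_*(Y/p)$ as $v_1^e$. The $u_1$-torsion of $E_*(Y/p)$ is killed by a fixed power of $v$. Let $M_t$ be the quotient of $E_t(Y/p)$ by this torsion, and give $Q_t=M_t[1/u_1]$ the norm with unit ball $M_t$. The map $v\colon Q_t\to Q_{t+|v|}$ is an equivariant isomorphism which multiplies norms by $|u_1|^e$, so operator norms on $Q_t$ are periodic in $t$. Using Lemma \ref{invertible}, choose $b_0$, an element $\gamma_0\in U_{b_0}$, and constants $c<1$ and $C$ such that on every $Q_t$,
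\[\|g-1\|\le c\ \text{ for all }g\in U_{b_0},\qquad\|(\gamma_0-1)^{-1}\|\le C.\]

Choose $b=b_0+n$ so large that $c^{p^b-1}C<1$, and put $U=U_b$ and $\gamma=\gamma_0^{p^n}$. Let $J$ be the augmentation ideal of $\Omega=\F_p[[U]]$. Every element of $U$ is the $p^n$th power of an element of $U_{b_0}$, and we are in characteristic $p$. Hence $J$ acts with norm at most $c^{p^n}$, while $\|(\gamma-1)^{-1}\|\le C^{p^n}$.

The group $U$ is uniform, so the $J$-adic associated graded of $\Omega$ is a polynomial ring on four generators \cite{Laz65}. Its Koszul resolution lifts to a filtered resolution $P_\bullet\to\F_p$ of length $4$ by finite free $\Omega$-modules. The differentials are strict, and the basis of $P_s$ lies in filtration $s$.

Let $\phi(g)=\gamma g\gamma^{-1}$. Commutators in $U$ lie in $U_{2b}$ and are thus $p^b$th powers in $U$. So $\phi-1$ raises the $J$-adic filtration of $\Omega$ by at least $p^b-1$. By induction on $s$ and strictness, $\phi$ extends to a $\phi$-semilinear chain map $\tilde\phi\colon P_\bullet\to P_\bullet$ such that $\tilde\phi-1$ also raises filtration by at least $p^b-1$.

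Consider the chain map $\Theta(w)=\gamma^{-1}\circ w\circ\tilde\phi$ on $\Hom_\Omega(P_\bullet,Q_t)$. It preserves the subcomplex $\Hom_\Omega(P_\bullet,M_t)$. It induces the identity on the cohomology $H^*_c(U;M_t)$ of this subcomplex, because inner automorphisms act trivially. In terms of the bases of the $P_s$, the map $\Theta$ differs from the componentwise action of $\gamma^{-1}$ by an operator of norm at most $c^{p^n(p^b-1)}$. By the choice of $b$, it follows that $\Theta-1$ is invertible, with inverse of norm at most $C^{p^n}$.

Choose $N$ with $|u_1|^{eN}C^{p^n}\le1$. If $w$ is a cocycle with values in $M_t$, then $w'=(\Theta-1)^{-1}v^Nw$ is a cocycle with values in $M_{t+N|v|}$. Therefore $v^Nw=(\Theta-1)w'$ is a coboundary. We conclude that a fixed power of $v$ annihilates $H^*_c(U;E_*(Y/p))$.

These groups vanish above cohomological degree $4$, so the descent spectral sequence \cite{DH04} shows that $E^{hU}\ot Y$ has a $v_1$-exponent. Finally, $S_{K(2)}\to E^{hU}$ is a finite Galois extension which admits descent \cite[\S10]{Mat16}. Hence $S_{K(2)}$ is a retract of a finite stage of the associated Amitsur complex, whose terms are finite products of copies of $E^{hU}$. Thus $Y$ lies in the thick subcategory generated by $E^{hU}\ot Y$, and it has a $v_1$-exponent as well.
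\end{proof}

\end{document}
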